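\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb,enumerate}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\theoremstyle{plain}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[The]{Remark}
\numberwithin{equation}{section}

\title{Scalable Exponential Trend to Equilibrium for Maxwell Collisions,\\ with the Optimal Exponent}
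\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Kac's conservative $N$-particle system with Maxwell collisions in dimension $d\geq3$. Rousset proved that it approaches equilibrium in quadratic Wasserstein distance at a power law rate, uniformly in $N$. We prove that the trend is exponential, uniformly in $N$ and in the normalized angular kernel, under a bound on one moment of order $p>2$. For every kernel without Grad's cut-off we also determine the best exponent for large exchangeable systems. For the squared distance, it is the smaller of the relaxation rate of the $p$-th moment and twice the relaxation rate of the heat flux. The same exponent is reached for the entropy and the Fisher information of regular data. Two counter-examples show that neither term in the minimum can be improved. The proofs combine an infinitesimal parallel coupling, an integration by parts in the collision parameters, and an estimate on the gradient of permutation symmetric functions.
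\end{abstract}

\tableofcontents

\section{Summary and contents}
\subsection{Summary}
Fix $d\geq3$, let $N\geq2$, and write $\av{\cdot}=\frac1N\sum_{i=1}^N$ for the average over particles. Kac's system is a Markov process $t\mapsto V_t$, with law $\pi_t$, on the sphere of conservation laws
\[
\Sigma=\bigl\{v\in(\R^d)^N:\ \av{v}=0,\ \av{|v|^2}=1\bigr\}.
\]
It is reversible for the uniform probability $\sigma$ on $\Sigma$. Each pair of particles collides with scattering angle $\theta$ at rate $b(\dd\theta)/N$. Here $b$ is an arbitrary positive measure on $(0,\pi/2]$, finite or not, and the time unit is fixed by
\begin{equation}\label{eq:levy}
\int\sin^2\theta\,b(\dd\theta)=1 .
\end{equation}
Angles above $\pi/2$ give nothing new for exchangeable laws, since $\theta\to\pi-\theta$ only swaps the outgoing velocities. We set
\[
\calW^2(\pi,\sigma)=\inf_{V\sim\pi,\ U\sim\sigma}\E\av{|V-U|^2},\qquad M_p(\pi)=\int\av{|v|^p}\,\dd\pi\geq1 .
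\]

Rousset \cite{R1,R2} showed that a moment of order $p>2$ gives an $N$-uniform decay like $t^{-\alpha}$, for $\alpha<(p-2)/2$, of the permutation symmetrized version of $\calW$. That version is at most $\calW$. We prove
\begin{equation}\label{eq:main}
\calW^2(\pi_t,\sigma)\leq C\,M_p(\pi_0)\,e^{-rt}
\end{equation}
for all $N$, $b$ and $\pi_0$, with $C$ and $r>0$ depending only on $d$ and $p$.

We then identify the best $r$. Throughout the paper $c=\cos(\theta/2)$ and $s=\sin(\theta/2)$, and
\begin{equation}\label{eq:rho}
\lambda_q=\int(1-c^q-s^q)\,b(\dd\theta),\qquad \rho_p=\min(\lambda_p,1)=\min(\lambda_p,2\lambda_4).
\end{equation}
If $b$ has infinite mass, then \eqref{eq:main} holds for every $r<\rho_p$, for exchangeable data and all large $N$. It fails for every $r>\rho_p$. The scope of these results is as follows.
\begin{description}
\item[Moments] Every order $p>2$ is covered, and \eqref{eq:main} needs no regularity or chaos assumption.
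\item[Kernels] Exponential decay holds for all kernels. The optimal exponent is obtained for all kernels without cut-off, true Maxwell molecules included. For a finite kernel we reach $\rho_p-\eps$ only if its mass exceeds a threshold depending on $\eps$. The exact exponent for finite kernels is left open.
\item[Number of particles] The exponent $\rho_p-\eps$ is obtained for $N$ above a threshold that does not depend on time. We do not decide the endpoint $r=\rho_p$.
\end{description}

The proof follows the score $\nabla\log(\dd\pi_t/\dd\sigma)$ along the infinitesimal version of Rousset's parallel coupling. This coupling contracts poorly when the perturbation sits on fast particles. We therefore weight each particle by $|v_i|^{p-2}$, and the weighted norm relaxes at rate $\lambda_p$. This is enough for exponential decay.

The optimal exponent needs two more steps. First, collisions trade Fisher information for entropy, at a speed of the order of the mass of $b$. Second, the entropy of an exchangeable law is controlled by the low Fourier modes of the perturbed empirical measure, up to a small multiple of the weighted Fisher information. These modes obey the linearized Boltzmann equation.

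\subsection{Contents}
Section~\ref{sec:results} discusses earlier work, states the results and gives the two counter-examples. Section~\ref{sec:facts} collects standard facts. Section~\ref{sec:coupled} introduces the infinitesimal coupling and computes the evolution of the functionals we use. Section~\ref{sec:ineq} proves the static inequalities relating these functionals and deduces the theorems.

\section{Context and results}\label{sec:results}
\subsection{Context}
\begin{description}
\item[Coupling] Tanaka \cite{Tan} proved that the Boltzmann equation for Maxwell molecules does not expand the quadratic Wasserstein distance. The quantitative $N$-particle version is due to Rousset \cite{R1,R2}, and is the work closest to ours. His estimate was extended by Cortez and Fontbona \cite{CF}. An algebraic relaxation bound is also what is used for the Landau particle system in the recent paper \cite{FLW}. Rousset's counter-examples exclude a linear inequality between the unweighted distance and its dissipation. They do not exclude \eqref{eq:main}. For Kac's one-dimensional caricature, Hauray \cite{Hau} proved an $N$-uniform contraction for a quartic cost.
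\item[Kac's program] Relating the relaxation of the particle system to that of the kinetic equation is a problem of Kac \cite{Kac}. Mischler and Mouhot \cite{MM} obtained $N$-uniform, non-exponential rates through propagation of chaos. The spectral gap is bounded below uniformly in $N$ \cite{CGL}, but $L^2$ norms of chaotic data grow exponentially with $N$. The entropy production constant of the caricature is exactly of order $1/N$ \cite{GWX}. We know of no earlier $N$-uniform exponential bound, in Wasserstein distance or in entropy, for the system considered here.
\item[Kinetic equation] For $N=\infty$, exponential convergence at or near the rate $\lambda_4$ is known in strong norms, under moment and regularity assumptions \cite{CGT,DR}. Section~\ref{sec:low} adapts to the particle system Bobylev's identity \cite{Bob} and the Fourier norms of \cite{GTW,CGT}.
\item[Fisher information] Its monotonicity for Maxwell collisions goes back to McKean, Toscani and Villani; see \cite{Vil}, and \cite{MM} for the particle system. Lemma~\ref{lem:coupling}(iii) is a weighted form of that argument.
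\item[Other borrowed ideas] Lemma~\ref{lem:povzner} is an inequality of Povzner type. Lemma~\ref{lem:special} is the infinitesimal form of the special inequality of \cite{R1}, and is related to \cite{DV}. Lemma~\ref{lem:sphere} is an integration by parts in the manner of Bismut \cite{Bis}, used as in \cite{HM}. Lemma~\ref{lem:sym} is akin to the comparison of permutation invariant and separable estimators in \cite{GR,HN}.
\end{description}

\subsection{Entropy and Fisher information}
A \emph{tangent pair} $(v,\delta)$ consists of $v\in\Sigma$ and $\delta\in(\R^d)^N$ with $\sum_i\delta_i=0$ and $\sum_iv_i\cdot\delta_i=0$. The norm $|\delta|^2=\sum_i|\delta_i|^2$ is not normalized. A \emph{form} is a bounded measurable family $g(v,\cdot)$ of quadratic forms on the tangent spaces of $\Sigma$. For a positive $C^1$ probability density $F$ with respect to $\sigma$, let
\[
H(F)=\int F\log F\,\dd\sigma,\qquad I_g(F)=\int g(v,\nabla\log F)\,F\,\dd\sigma .
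\]
The choice $g=|\delta|^2$ gives the Fisher information $I$. We identify laws with their densities, and extend $H$ and $I$ to all laws as usual, as weakly lower semicontinuous functionals. Fix $p>2$ and define
\begin{equation}\label{eq:phi}
x_i=(1+|v_i|^2)^{1/2},\qquad \phi(v,\delta)=\sum_ix_i^{p-2}|\delta_i|^2+\av{x^p}\,|\delta|^2\ \geq|\delta|^2 .
\end{equation}

\subsection{Results}
We prove the three estimates
\begin{align}
\calW^2(\pi_t,\sigma)&\leq C e^{-rt}\,M_p(\pi_0),\label{eq:W}\\
\tfrac1N H(\pi_t)&\leq Ce^{-rt}\bigl(M_p(\pi_0)+\tfrac1NI(\pi_0)\bigr),\label{eq:H}\\
I(\pi_t)&\leq Ce^{-rt}\,I_\phi(\pi_0),\label{eq:I}
\end{align}
for all $t\geq0$. In the last one, $\pi_0$ is assumed to have a positive $C^1$ density.

\begin{The}[Exponential trend]\label{thm:1}
Let $d\geq3$ and $p>2$. There are $r>0$ and $C$, depending only on $d$ and $p$, such that \eqref{eq:W}--\eqref{eq:I} hold for every $N\geq2$, every kernel satisfying \eqref{eq:levy}, and every initial law on $\Sigma$.
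\end{The}

\begin{The}[Optimal exponent]\label{thm:2}
Let $d\geq3$, $p>2$ and $\eps>0$. There is $\bar b=\bar b(d,p,\eps)<\infty$ with the following property. Suppose that $b$ satisfies \eqref{eq:levy} and has total mass greater than $\bar b$, for instance infinite mass. Then there are $C$ and $N_0$, depending only on $d,p,\eps,b$, such that \eqref{eq:W}--\eqref{eq:I} hold with
\[
r=\min(\lambda_p,1)-\eps
\]
for every $N\geq N_0$ and every exchangeable initial law on $\Sigma$.
\end{The}

Together with the counter-examples below, this determines the exponent.

\begin{Cor}\label{cor:exp}
Let $b$ have infinite mass, and let $p>2$ and $M\geq2^p$. Then
\[
\lim_{t\to\infty}-\frac1t\log\Bigl(\limsup_{N\to\infty}\ \sup_{\pi_0}\ \calW^2(\pi_t,\sigma)\Bigr)=\min(\lambda_p,1),
\]
where the supremum is over exchangeable laws with $M_p(\pi_0)\leq M$.
\end{Cor}

The estimates pass to the space homogeneous Boltzmann equation. For infinite $b$, its solution is understood as the limit of the solutions with cut-off; see \cite{TV}.

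\begin{Cor}\label{cor:kin}
Let $f_t$ solve the Boltzmann equation with kernel $b$, where $f_0$ is centered and $\int|v|^2\dd f_0=1$. With $C$ and $r$ as in Theorem~\ref{thm:1}, or as in Theorem~\ref{thm:2} when it applies,
\[
W_2^2\bigl(f_t,\mathcal N(0,\Id/d)\bigr)\leq Ce^{-rt}\int|v|^p\,\dd f_0 .
\]
\end{Cor}

\begin{Rem}
Exchangeability cannot be dropped in Theorem~\ref{thm:2}. Each $v_i$ is an eigenfunction of the generator, with eigenvalue $-\int s^2\,b(\dd\theta)$. From a deterministic state, therefore, $\calW^2(\pi_t,\sigma)\geq\exp(-2t\int s^2\,b(\dd\theta))$. Moreover $2\int s^2\,b(\dd\theta)<1$ unless $b$ is the point mass at $\pi/2$.
\end{Rem}

\subsection{Two counter-examples}\label{sec:cex}
Both lemmas hold for every kernel. Their proofs use only the identities of Section~\ref{sec:facts} and the moment bound \eqref{eq:moment}.

\begin{Lem}[The exponent is at most $1$]\label{lem:cex1}
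For every $N\geq3$ there is an exchangeable $\pi_0$, with all speeds at most $2$, such that $\calW^2(\pi_t,\sigma)\geq e^{-t}/C$ for all $t$. The constant depends only on $d$.
\end{Lem}
\begin{proof}
Let $u=\lfloor N/3\rfloor/N\in[1/5,1/3]$. Give the velocity $\sqrt{(1-u)/u}\,e_1$ to $uN$ particles chosen at random, and $-\sqrt{u/(1-u)}\,e_1$ to the others. The heat flux $\av{|v|^2v}$ then has norm $(1-2u)/\sqrt{u(1-u)}\geq2^{-1/2}$. By \eqref{eq:flux} its expectation decays exactly like $e^{-t/2}$, and under $\sigma$ its expectation is zero. By Cauchy--Schwarz, the difference of the two expectations is at most
\[
C\,\calW(\pi_t,\sigma)\bigl(M_4(\pi_t)+M_4(\sigma)\bigr)^{1/2}.
\]
The fourth moments are bounded by \eqref{eq:moment}.
\end{proof}

\begin{Lem}[The exponent is at most $\lambda_p$]\label{lem:cex2}
For every large $t$ and all large even $N$ (depending on $t$), there is an exchangeable $\pi_0$ with $M_p(\pi_0)\leq2$ and
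\[
\calW^2(\pi_t,\sigma)\geq t^{1-p}e^{-\lambda_pt}/C .
\]
\end{Lem}
\begin{proof}
Let $S_t$ be the subordinator with jumps $\log c^{-2}$ at rate $c^2b(\dd\theta)$ and jumps $\log s^{-2}$ at rate $s^2b(\dd\theta)$. With $k=p/2-1$ we have $\E e^{-kS_t}=e^{-\lambda_pt}$.

Suppose first that $b$ is finite. Let $\ph$ be convex and nondecreasing on $[0,\infty)$, with $\ph(0)=0$. By \eqref{eq:split}, Jensen's inequality and superadditivity,
\[
\E\ph(|v_i'|^2)\geq\ph(c^2|v_i|^2)+\ph(s^2|v_j|^2).
\]
Hence $\calL\av{\ph(|v|^2)}\geq\av{(\calB_0\ph)(|v|^2)}$, where $\calB_0\ph(z)=\int[\ph(c^2z)+\ph(s^2z)-\ph(z)]\,b(\dd\theta)$. The semigroup $e^{t\calB_0}\ph(z)=\E[e^{S_t}\ph(ze^{-S_t})]$ preserves this class of functions. So $u\mapsto\E\av{(e^{(t-u)\calB_0}\ph)(|V_u|^2)}$ is nondecreasing. Taking $\ph(z)=(z-t^2)_+$, we get
\begin{equation}\label{eq:tail}
\E\av{(|V_t|^2-t^2)_+}\geq\E\av{(|V_0|^2-t^2e^{S_t})_+},
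\end{equation}
with $S_t$ independent of $V_0$. This extends to infinite $b$ by truncation.

We have $e^{-\lambda_pt}=k\int_0^\infty e^{-ky}\Prob(S_t\leq y)\,\dd y$, and the range $ky>1+\lambda_pt$ contributes at most $e^{-1-\lambda_pt}$. So there is $y\geq0$ with
\[
e^{-ky}\Prob(S_t\leq y)\geq\frac{e^{-\lambda_pt}}{2(1+\lambda_pt)} .
\]
Let $R^2=2t^2e^y$ and $N\geq4R^p$. Give the velocities $\pm Re_1$, in equal numbers, to a fraction of the particles lying between $R^{-p}/2$ and $R^{-p}$. Give $\pm ae_1$ to the others, where $a\leq1$ is fixed by the energy, and permute at random. Then $M_p\leq2$, and the right side of \eqref{eq:tail} is at least
\[
\tfrac14R^{2-p}\,\Prob(S_t\leq y)\geq t^{1-p}e^{-\lambda_pt}/C .
\]
Finally $(|v|^2-t^2)_+\leq8|v-u|^2+8(|u|-t/2)_+^2$ for $u,v\in\R^d$. When $u$ is a velocity under $\sigma$, the last term has expectation at most $Ce^{-t^2/C}$.
\end{proof}

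\section{Standard notation and facts}\label{sec:facts}
Constants $C$ depend on $d$, $p$ and the parameters already fixed, never on $N$. The symbol $o(1)$ refers to $N\to\infty$. Both are uniform in $b$ unless stated otherwise.

We have $c^2\geq1/2$ and $\int s^2\,b(\dd\theta)\leq1/2$. The function $q\mapsto\lambda_q$ is concave and increasing, with $\lambda_2=0$ and $\lambda_4=1/2$. In particular $\rho_p\geq\min(1/2,(p-2)/4)$.

\subsection{Scattering}
For a pair $(i,j)$ let $w=v_i-v_j$ and $n=w/|w|$, with $n$ an arbitrary unit vector if $w=0$. Let $l$ be uniform on the unit sphere of $n^\perp$, and define
\[
Ja=(n\cdot a)\,l-(l\cdot a)\,n,\qquad T=\cos\theta\,\Id+\sin\theta\,J .
\]
The matrix $T$ rotates the plane $(n,l)$ by $\theta$ and multiplies its orthogonal complement by $\cos\theta$. For $\delta\in(\R^d)^N$ put
\begin{equation}\label{eq:coll}
\delta_i'=\tfrac12(\delta_i+\delta_j)+\tfrac12T(\delta_i-\delta_j),\qquad
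\delta_j'=\tfrac12(\delta_i+\delta_j)-\tfrac12T(\delta_i-\delta_j),
\end{equation}
and leave the other coordinates unchanged. The choice $\delta=v$ gives the post-collisional state $v'$, with direction $n'=Tn$. Expanding the square and using $\|T\|\leq1$,
\begin{equation}\label{eq:split}
|\delta_i'|^2\leq c^2|\delta_i|^2+s^2|\delta_j|^2+2cs\,\delta_j\cdot J\delta_i,\qquad\text{with equality for }\delta=v .
\end{equation}
The last term is odd in $l$. With $\E$ denoting the average over $l$, the generator is
\[
\calL=\frac1N\sum_{i<j}\int(K^{ij}_\theta-1)\,b(\dd\theta),\qquad K^{ij}_\theta\ph(v)=\E\ph(v').
\]
This is the time scale of \cite{R2}; the generator of \cite{R1} is $2\calL$. In sums over ordered pairs we include the terms $i=j$, for which nothing moves.

Each $K_\theta^{ij}$ is self-adjoint in $L^2(\sigma)$. It multiplies a spherical harmonic of degree $\ell$ in $n$ by $P_\ell(\cos\theta)$, where $P_\ell$ is the Gegenbauer polynomial with $P_\ell(1)=1$. It therefore preserves polynomials of bounded degree, on which $K_\theta^{ij}-1=O(\theta^2)$.

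Let $b_n$ be the restriction of $b$ to $\theta\geq1/n$, rescaled to satisfy \eqref{eq:levy}. The corresponding semigroups converge on polynomials, and their limit defines the process for infinite $b$. The laws $\pi_t$ converge weakly, $\lambda_p(b_n)\to\lambda_p(b)$, and the left sides of \eqref{eq:W}--\eqref{eq:I} are lower semicontinuous. \emph{From now on we assume that $b$ is finite}, and we keep track of the dependence of constants on $b$.

\subsection{Fourier variables}
Let $\hat\mu(\xi)=\av{e^{\ii\xi\cdot v}}$. Put $\xi^\pm=\frac12(\xi\pm|\xi|\omega)$, where $\omega$ is uniform among the unit vectors at angle $\theta$ from $\xi$. Then $|\xi^+|=c|\xi|$ and $|\xi^-|=s|\xi|$. Bobylev's identity \cite{Bob} states that $\E e^{\ii\xi\cdot v_i'}=\E e^{\ii\xi^+\cdot v_i+\ii\xi^-\cdot v_j}$. Summing over all $(i,j)$ gives, for every $N$,
\begin{equation}\label{eq:bob}
\calL\hat\mu(\xi)=\int\E\bigl[\hat\mu(\xi^+)\hat\mu(\xi^-)-\hat\mu(\xi)\bigr]\,b(\dd\theta).
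\end{equation}

Let $\calB\ph(\xi)=\int\E[\ph(\xi^+)+\ph(\xi^-)-\ph(\xi)]\,b(\dd\theta)$. By the Funk--Hecke formula, $-\calB$ multiplies a homogeneous polynomial of degree $k$ and harmonic degree $\ell$ by $\int[1-c^kP_\ell(c)-s^kP_\ell(s)]\,b(\dd\theta)$. Using $P_1(z)=z$, $P_2(z)=\frac{dz^2-1}{d-1}$ and $P_3(z)=\frac{(d+2)z^3-3z}{d-1}$, these eigenvalues are
\begin{equation}\label{eq:eig}
\frac d{2(d-1)},\quad\frac12,\quad\frac{3d}{4(d-1)}\qquad\text{for }(k,\ell)=(2,2),\ (3,1),\ (3,3).
\end{equation}
On $\Sigma$ we have $\hat\mu-1=O(|\xi|^2)$, so $\calL(\hat\mu-1)=\calB(\hat\mu-1)+O(|\xi|^4)$. The terms of order two and three give, with $\Gamma=\av{v\otimes v}$,
\begin{equation}\label{eq:flux}
\calL\Gamma=-\tfrac d{2(d-1)}\bigl(\Gamma-\tfrac1d\Id\bigr),\qquad \calL\av{|v|^2v}=-\tfrac12\av{|v|^2v}.
\end{equation}

\subsection{Heat flow on $\Sigma$}
Let $R_\tau=e^{\tau\Delta_\Sigma}$. The rotations of $v_i-v_j$ are isometries of $\Sigma$, and $K^{ij}_\theta$ is scalar on each isotypic component of their action. Hence $R_\tau$ commutes with the Kac semigroup.

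The sphere $\Sigma$ has dimension $Nd-d-1\geq N$ and Ricci curvature at least $1/2$. We use the following classical facts \cite{BGL,OV}:
\begin{equation}\label{eq:heat}
I(\pi R_\tau)\leq e^{-\tau}I(\pi),\qquad H(\pi)=\int_0^\infty I(\pi R_\tau)\,\dd\tau,\qquad \sqrt N\,\calW(\pi,\sigma)\leq\int_0^\infty\sqrt{I(\pi R_\tau)}\,\dd\tau .
\end{equation}
We also use the integrated Li--Yau inequality \cite{LY}: the heat kernel at time $\tau$ has Fisher information at most $\dim\Sigma/(2\tau)$.

\begin{Lem}\label{lem:heat}
For every law $\pi$ on $\Sigma$ and every $\tau>0$, we have $I_\phi(\pi R_\tau)\leq CNM_p(\pi)/\tau$.
\end{Lem}
\begin{proof}
By convexity we may take $\pi$ to be the point mass at some $u\in\Sigma$. A sample of the heat kernel is $v=\cos\alpha\,u+\sin\alpha\,z$, where $z$ is uniform on $\Sigma\cap u^\perp$ and independent of $\alpha$. The score at $v$ is a function of $\alpha$ times the unit vector $e=N^{-1/2}(\sin\alpha\,u-\cos\alpha\,z)$, and
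\[
\phi(v,e)\leq C\av{1+|u|^p+|z|^p}.
\]
The vector $z$ is uniform on the sphere of radius $\sqrt N$ of a subspace of dimension at least $N$, so $\E\av{|z|^p}\leq C$. The Li--Yau inequality concludes.
\end{proof}

\section{Coupled collisions}\label{sec:coupled}
\subsection{The infinitesimal coupling}
Formula \eqref{eq:coll} maps a tangent pair $(v,\delta)$ to a tangent pair $(v',\delta')$, because $T^{\top}Tw=w$. It is the derivative of the spherical coupling of \cite{R1}. Its generator is
\[
\calA g(v,\delta)=\frac1N\sum_{i<j}\int\E\bigl[g(v',\delta')-g(v,\delta)\bigr]\,b(\dd\theta).
\]
Write $\delta_{ij}^\perp$ for the component of $\delta_i-\delta_j$ orthogonal to $v_i-v_j$. The coupling creation and its truncated version are the forms
\[
\cc_0=\frac1N\sum_{i<j}|\delta_{ij}^\perp|^2,\qquad \cc=\frac1N\sum_{i<j}|\delta_{ij}^\perp|^2\,\one_{|v_i-v_j|>1/8}\leq\cc_0 .
\]

\begin{Lem}\label{lem:coupling}
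Write $K=K_\theta^{ij}$.
\begin{enumerate}[(i)]
\item $K$ is bounded on $C^1(\Sigma)$, and $\nabla(K\ph)(v)\cdot\delta=\E[\nabla\ph(v')\cdot\delta']$.
\item $|\delta'|\leq|\delta|$ and $\calA|\delta|^2\leq-\frac14\cc_0$.
\item Let $g$ be a nonnegative form, let $g'(v,\delta)=\E g(v',\delta')$, and let $F$ be a positive $C^1$ density. Then $I_g(KF)\leq I_{g'}(F)$. Moreover $F_t=e^{t\calL}F$ satisfies $\frac{\dd}{\dd t}I_g(F_t)\leq I_{\calA g}(F_t)$.
\end{enumerate}
\end{Lem}
\begin{proof}
(i) Move $w\neq0$ with velocity $\dot w$, and transport $l$ by $\dot l=-(l\cdot\dot n)n$. This keeps $l$ uniform in $n^\perp$. The derivative of $w'=\cos\theta\,w+\sin\theta\,|w|\,l$ is then $T\dot w$, which gives the formula. The right side extends continuously to $w=0$, because $\E T=\cos\theta\,\Id$ does not depend on $n$.

(ii) Let $a$ be the component of $\delta_i-\delta_j$ orthogonal to both $n$ and $l$. Then $|\delta'|^2-|\delta|^2=-\frac12\sin^2\theta\,|a|^2$, and $\E|a|^2=\frac{d-2}{d-1}|\delta_{ij}^\perp|^2\geq\frac12|\delta_{ij}^\perp|^2$.

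(iii) Let $v\sim\sigma$ and $\delta=\nabla\log F(v)$. The pair $(v,v')$ is reversible, and the matrix of the reversed collision is $T^\top$. By (i),
\[
KF(v')=\E[F(v)\mid v'],\qquad\nabla KF(v')=\E[F(v)\,\delta'\mid v'] .
\]
The first claim follows from Jensen's inequality for the convex function $(a,z)\mapsto g(v',z)/a$.

Since $b$ is finite, $t\mapsto F_t$ is differentiable in $C^1(\Sigma)$. By convexity of $I_g$,
\begin{equation}\label{eq:conv}
\frac{\dd}{\dd t}I_g(F_t)\leq\frac1N\sum_{i<j}\int\bigl[I_g(K^{ij}_\theta F_t)-I_g(F_t)\bigr]\,b(\dd\theta),
\end{equation}
which gives the second claim. Note that \eqref{eq:conv} also holds with $H$ in place of $I_g$.
\end{proof}

By (ii), every nonnegative function $\psi$ of $v$ satisfies
\begin{equation}\label{eq:prod}
\calA(\psi|\delta|^2)\leq|\delta|^2\calL\psi .
\end{equation}

\subsection{Fast particles and anisotropy}
\begin{Lem}\label{lem:povzner}
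For every $\eps>0$ there is $C$ such that
\begin{equation}\label{eq:moment}
\calL\av{x^p}\leq-(\lambda_p-\eps)\av{x^p}+C,\qquad \calA\phi\leq-(\lambda_p-\eps)\phi+C|\delta|^2 .
\end{equation}
\end{Lem}
\begin{proof}
Let $k=p/2-1$ and $m=\max(p-2,2)<p$. Consider numbers $x,y\geq1$ and $\alpha,\beta\geq0$, together with $|\zeta|\leq2csxy$ and $|\zeta'|\leq2cs\alpha\beta$. Put $u=c^2x^2+s^2y^2$. We claim that
\begin{multline}\label{eq:pov}
\frac12\sum_\pm(c^2\alpha^2+s^2\beta^2\pm\zeta')(u\pm\zeta)^k\\
\leq(c^p+\eps s^2)\alpha^2x^{2k}+(s^p+\eps s^2)\beta^2y^{2k}+Cs^2(\alpha^2y^m+\beta^2x^m).
\end{multline}

The left side equals $(c^2\alpha^2+s^2\beta^2)E_++\zeta'E_-$, where $E_\pm=\frac12[(u+\zeta)^k\pm(u-\zeta)^k]$. Since $|\zeta|\leq u$,
\[
E_+\leq u^k+Cu^{k-2}\zeta^2,\qquad |E_-|\leq Cu^{k-1}|\zeta| .
\]
Let $D=x^{2k-2}+y^{2k-2}$. For $z\in[c^2x^2,u]$ we have $z^{k-1}\leq CD$. Also $\zeta^2\leq4s^2y^2u$. Therefore
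\[
E_+\leq(cx)^{2k}+Cs^2y^2D,\qquad|\zeta'E_-|\leq Cs^2\alpha\beta(x^{2k-1}y+xy^{2k-1}).
\]
We use this bound on $E_+$ for the term $c^2\alpha^2E_+$. For the term $s^2\beta^2E_+$ we use instead
\[
E_+\leq(cx+sy)^{2k}\leq(s^{2k}+\eps/2)y^{2k}+Cx^{2k}.
\]
The mixed terms are handled by
\[
\alpha\beta x^{2k-1}y\leq\alpha^2x^{2k-2}y^2+\beta^2x^{2k},\qquad x^{2k-2}y^2\leq\eta x^{2k}+C_\eta y^m,
\]
with $\eta$ small, and by the same inequalities with $(\alpha,x)$ and $(\beta,y)$ exchanged. This proves \eqref{eq:pov}.

By \eqref{eq:split} and the symmetry $l\to-l$, the claim bounds $\E[|\delta_i'|^2(x_i')^{p-2}]$, with $(x,y,\alpha,\beta)=(x_i,x_j,|\delta_i|,|\delta_j|)$. It also bounds $\E(x_i')^p$, with $(\alpha,\beta,\zeta')=(x,y,\zeta)$. Let $\phi_1=\sum_ix_i^{p-2}|\delta_i|^2$. Summing over all $(i,j)$ and using $\av{x^2}=2$,
\[
\calA\phi_1\leq-(\lambda_p-\eps)\phi_1+C\av{x^m}|\delta|^2,\qquad \calL\av{x^p}\leq-(\lambda_p-\eps)\av{x^p}+C\av{x^m}.
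\]
Since $m<p$, we have $C\av{x^m}\leq\eps\av{x^p}+C'$. We conclude with \eqref{eq:prod}, after renaming $\eps$.
\end{proof}

The coupling creation degenerates when the velocities are aligned. We detect this with
\[
\psi=\|\Gamma-\Id/d\|_{\rm HS}^2=\Tr\Gamma^2-1/d .
\]
A collision changes $\Gamma$ by $\frac{|w|^2}{2N}(n'\otimes n'-n\otimes n)$, whose squared norm is $|w|^4\sin^2\theta/(2N^2)$. Moreover $\sum_{i<j}|v_i-v_j|^4=N^2(\av{|v|^4}+1+2\Tr\Gamma^2)$. With \eqref{eq:flux} this gives
\begin{equation}\label{eq:psi}
\calL\psi=-\frac d{d-1}\psi+\frac{\av{|v|^4}+1+2\Tr\Gamma^2}{2N}.
\end{equation}
As $|v_i|^2\leq N$, we have $\av{|v|^4}/N\leq N^{-\min(1,p/2-1)}\av{x^p}$. So \eqref{eq:prod} yields
\begin{equation}\label{eq:psi2}
\calA(\psi|\delta|^2)\leq-\psi|\delta|^2+o(1)\,\phi .
\end{equation}

\subsection{Low frequencies}\label{sec:low}
The perturbation of the empirical measure is described by
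\[
h(\xi)=\sqrt N\,\nabla_v\hat\mu(\xi)\cdot\delta=N^{-1/2}\sum_j\ii(\xi\cdot\delta_j)\,e^{\ii\xi\cdot v_j},\qquad|h(\xi)|\leq|\xi|\,|\delta| .
\]

\begin{Pro}\label{pro:low}
For all $\eps>0$ and $\Xi\geq1$ there is a nonnegative form $W$ such that
\[
\frac1C\int_{|\xi|\leq\Xi}|h|^2\,\dd\xi\leq W\leq C\phi,\qquad\calA W\leq-(\rho_p-\eps)W+o(1)\,\phi .
\]
\end{Pro}
\begin{proof}
\emph{Choice of the norm.} Let $q_*=\min(p/2+1,4)$. By concavity, $2\lambda_{q_*}\geq\rho_p$. Choose $2<q<q'<q_*$ such that $[q,q']$ contains no integer and $q-2\geq(1-\eps/2)(q_*-2)$. By concavity again, $2\lambda_q\geq\rho_p-\eps/2$.

Write $h=P+\tilde h$, where $P$ is the Taylor polynomial of $h$ at $0$ of degree $\lfloor q\rfloor\in\{2,3\}$. Because $\delta$ is tangent, $P$ has no term of degree less than $2$, and its quadratic part is harmonic. Let $|P|^2$ be the sum of the squared $L^2(\mathbb S^{d-1})$ norms of the homogeneous parts of $P$, and let
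\[
\|\tilde h\|^2=\int_{|\xi|\leq\Xi}|\tilde h(\xi)|^2\,|\xi|^{-d-2q}\,\dd\xi,\qquad W=\|\tilde h\|^2+A|P|^2,
\]
with $A\geq1$ chosen below. The lower bound on $W$ is clear.

We have $\tilde h(\xi)=N^{-1/2}\sum_j\nabla e_\xi(v_j)\cdot\delta_j$, where $e_\xi(u)$ is the Taylor remainder of $e^{\ii\xi\cdot u}$. It satisfies
\begin{equation}\label{eq:taylor}
|\nabla^ae_\xi(u)|\leq C|\xi|^{q'}|u|^{q'-a},\qquad a=1,2 .
\end{equation}
Since $q'>q$, the function $|\xi|^{q'}$ has finite norm. Since $q'-1\leq p/2$,
\[
|P|+\|\tilde h\|\leq CN^{-1/2}\sum_j|\delta_j|\,x_j^{p/2}\leq C\phi^{1/2}\av{x^2}^{1/2}.
\]
This proves $W\leq C\phi$.

\emph{Drift.} By Lemma~\ref{lem:coupling}(i) we may differentiate \eqref{eq:bob}:
\[
\calA h(\xi)=\int\E\bigl[h(\xi^+)\hat\mu(\xi^-)+h(\xi^-)\hat\mu(\xi^+)-h(\xi)\bigr]\,b(\dd\theta).
\]
Both $h$ and $\hat\mu-1$ are $O(|\xi|^2)$, so $\calA P=\calB P$. By \eqref{eq:eig}, $\mathrm{Re}\,(P,\calA P)\leq-\frac12|P|^2$. Subtracting,
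\[
\calA\tilde h(\xi)=\int\E\bigl[\tilde h(\xi^+)\hat\mu(\xi^-)+\tilde h(\xi^-)\hat\mu(\xi^+)-\tilde h(\xi)\bigr]\,b(\dd\theta)+S(\xi),
\]
where
\[
S(\xi)=\int\E\bigl[P(\xi^+)(\hat\mu(\xi^-)-1)+P(\xi^-)(\hat\mu(\xi^+)-1)\bigr]\,b(\dd\theta).
\]
From $|\hat\mu(\xi)-1|\leq|\xi|^2/2$ we get $|S(\xi)|\leq C|P||\xi|^4$ for $|\xi|\leq\Xi$. As $q<4$, this gives $\|S\|\leq C|P|$.

If the direction of $\xi$ is uniform, so are those of $\xi^\pm$. In polar coordinates, the functions $\E|\tilde h(\xi^+)|$ and $\E|\tilde h(\xi^-)|$ thus have norms at most $c^q\|\tilde h\|$ and $s^q\|\tilde h\|$. Since $|\hat\mu|\leq1$,
\[
\mathrm{Re}\,(\tilde h,\calA\tilde h)\leq-\lambda_q\|\tilde h\|^2+C|P|\,\|\tilde h\| .
\]
For $A$ large, the drift terms therefore contribute at most $-(\rho_p-\eps)W$ to $\calA W$.

\emph{Jumps.} The rest of $\calA W$ is the sum of the squared jumps of $(P,\tilde h)$, weighted by their rates. In a collision, $|v_i'-v_i|\leq s|v_i-v_j|$ and $|\delta_i'-\delta_i|\leq s|\delta_i-\delta_j|$. By \eqref{eq:taylor}, and directly for $P$, the jump has norm at most
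\[
CN^{-1/2}\,s\,(|\delta_i|+|\delta_j|)(x_i+x_j)^{q'-1}.
\]
The total contribution is at most
\[
\frac CN\Bigl(\sum_i|\delta_i|^2x_i^{2q'-2}+|\delta|^2\av{x^{2q'-2}}\Bigr).
\]
This is $o(1)\phi$, because $2q'-2<p$ and $x_i^2\leq N+1$.
\end{proof}

\subsection{Smoothing by collisions}
Lemma~\ref{lem:coupling} removes a fraction of order $\theta^2$ of the angular Fisher information in each collision. A fixed fraction can be removed if one pays with entropy.

\begin{Lem}\label{lem:sphere}
Let $u$ be a positive $C^1$ function on $\mathbb S^{d-1}$, and let $Ku(n)=\E u(n')$ with $n'=\cos\theta\,n+\sin\theta\,l$. Then
\[
\int\frac{|\nabla Ku|^2}{Ku}\leq\frac34\int\frac{|\nabla u|^2}u+6(d-2)^2\cot^2\theta\int\bigl(u\log u-Ku\log Ku\bigr).
\]
\end{Lem}
\begin{proof}
For $e\perp n$ we have $Te=(e\cdot l)\,l'+\cos\theta\,\Pi e$. Here $l'=Tl$, and $\Pi$ is the projection on $\{n,l\}^\perp$. On the sphere $\mathbb S^{d-2}$ of the variable $l$, the gradients of $u(n')$ and of $e\cdot l$ are $\sin\theta\,\Pi\nabla u(n')$ and $\Pi e$. The Laplacian of $e\cdot l$ is $-(d-2)\,e\cdot l$. Integrating by parts in $l$ in the identity $\nabla Ku(n)\cdot e=\E[\nabla u(n')\cdot Te]$ gives
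\[
\nabla Ku(n)=\E\bigl[(l'\cdot\nabla u(n'))\,l\bigr]+(d-2)\cot\theta\,\E\bigl[(u(n')-Ku(n))\,l\bigr].
\]
Now use $|a+a'|^2\leq\frac32|a|^2+3|a'|^2$. Apply Cauchy--Schwarz to the first term and Pinsker's inequality to the second:
\[
\frac{|\nabla Ku(n)|^2}{Ku(n)}\leq\frac32\,\E\frac{(l'\cdot\nabla u(n'))^2}{u(n')}+6(d-2)^2\cot^2\theta\ \E\Bigl[u(n')\log\frac{u(n')}{Ku(n)}\Bigr].
\]
Integrate over $n$. Then $n'$ is uniform, and $l'$ is a uniform unit tangent vector at $n'$. The first term therefore gains the factor $1/(d-1)\leq1/2$.
\end{proof}

\begin{Pro}\label{pro:smooth}
For $L\geq1$ let $\kappa_L=\frac18\int\min(1,L\sin^2\theta)\,b(\dd\theta)$. There is $C_d$, depending only on $d$, such that every positive $C^1$ solution satisfies
\[
\frac{\dd}{\dd t}\bigl(I(F_t)+C_dL\,H(F_t)\bigr)\leq-\kappa_L\,I_\cc(F_t).
\]
\end{Pro}
\begin{proof}
Fix $(i,j)$ and $\theta$, and write $K=K^{ij}_\theta$. Let $g_{ij}=\frac12|\delta_{ij}^\perp|^2\one_{|w|>1/8}$. The nonnegative form $|\delta|^2-g_{ij}$ does not increase in this collision. By Lemma~\ref{lem:coupling}(iii), its Fisher information is not increased by $K$.

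Disintegrate $\sigma$ along the spheres on which only $n$ varies. For $\delta=\nabla\log F$ we have $\frac12|\delta_{ij}^\perp|^2=2|w|^{-2}|\nabla_n\log F|^2$. Apply Lemma~\ref{lem:sphere} on each sphere with $|w|>1/8$. The entropy drop is nonnegative on every sphere, so
\[
I(KF)-I(F)\leq-\tfrac14I_{g_{ij}}(F)+\frac{C_d}{\sin^2\theta}\bigl(H(F)-H(KF)\bigr).
\]
The left side is nonpositive. We may therefore multiply the right side by $\min(1,L\sin^2\theta)$. It remains to sum, using \eqref{eq:conv} for $I$ and for $H$.
\end{proof}

\section{Coupling / coupling creation inequalities}\label{sec:ineq}
\subsection{The special inequality and a Lyapunov form}
We write $|a\wedge a'|^2=|a|^2|a'|^2-(a\cdot a')^2$.

\begin{Lem}\label{lem:special}
Let $X,Y$ be bounded centered random vectors in $\R^d$ with $\E X\cdot Y=0$. Let $(X_*,Y_*)$ be an independent copy of the pair, and let $\Gamma_X=\E X\otimes X$. Then
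\[
\E|(X-X_*)\wedge(Y-Y_*)|^2\geq2\bigl(\Tr\Gamma_X-\|\Gamma_X\|\bigr)\,\E|Y|^2 .
\]
\end{Lem}
\begin{proof}
By centering, $X\wedge Y+X_*\wedge Y_*$ and $X\wedge Y_*+X_*\wedge Y$ are orthogonal in $L^2$. The squared norm of the second one is
\[
2\bigl(\Tr\Gamma_X\,\E|Y|^2-\E\,Y\cdot\Gamma_XY\bigr)+2\|\E X\otimes Y\|_{\rm HS}^2-2(\E X\cdot Y)^2 .\qedhere
\]
\end{proof}

\begin{Lem}\label{lem:coerc}
For every $\eta\in(0,1)$ there is $C_\eta$ such that all tangent pairs satisfy
\[
|\delta|^2\leq C_\eta\,\cc+\eta\,\phi+36\,\psi|\delta|^2 .
\]
\end{Lem}
\begin{proof}
We may assume $\psi\leq1/36$ and $\av{x^p}\leq1/\eta$, since otherwise the inequality is trivial. Then $\|\Gamma\|\leq\frac1d+\frac16\leq\frac12$.

Let $E=\{i:|v_i|\leq R\}$, so that $\av{x^2\one_{E^c}}\leq R^{2-p}/\eta$. We can choose $R$, depending only on $d,p,\eta$, so large that $24R^{2-p}\leq\eta$ and the following hold.
\begin{itemize}
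\item $|E|\geq N/2$.
\item The covariance $\Gamma_E$ of the velocities indexed by $E$ satisfies $\Tr\Gamma_E-\|\Gamma_E\|\geq1/4$.
\item $|u|^2\leq2|u\one_E|^2$ for every vector of the form $u_i=a+\beta v_i$, with $a\in\R^d$ and $\beta\in\R$.
\end{itemize}
Choose $u$ of this form such that $u\one_E$ is the orthogonal projection of $\delta\one_E$. Let $Y=(\delta-u)\one_E$. Then $|u|\leq\sqrt2|\delta|$, and $\delta\cdot u=0$ because $\delta$ is tangent. So
\[
|\delta|^2=\delta\cdot(\delta-u)\leq|\delta|\,|Y|+3|\delta|\,|\delta\one_{E^c}| .
\]
Apply Lemma~\ref{lem:special} to the centered velocities and to $Y$, under the uniform law on $E$. Subtracting $u$ does not change the wedge products, so
\[
|Y|^2\leq\frac8N\sum_{i<j,\ i,j\in E}|v_i-v_j|^2|\delta_{ij}^\perp|^2\leq32R^2\cc+\frac18|\delta|^2 .
\]
For the pairs with $|v_i-v_j|\leq1/8$ we used $\frac1N\sum_{i<j}|\delta_i-\delta_j|^2=|\delta|^2$. Hence
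\[
|\delta|^2\leq2|Y|^2+18|\delta\one_{E^c}|^2\leq64R^2\cc+\tfrac14|\delta|^2+18R^{2-p}\phi .\qedhere
\]
\end{proof}

\begin{Pro}\label{pro:lyap}
For every $\eps>0$ there are $A,B,N_0$, depending only on $d,p,\eps$, such that the form $g=\phi+A\psi|\delta|^2$ satisfies, for $N\geq N_0$,
\[
\phi\leq g\leq(1+A)\phi,\qquad\calA g\leq-(\rho_p-\eps)\,g+B\,\cc .
\]
\end{Pro}
\begin{proof}
Let $C_0\geq1$ be the constant in \eqref{eq:moment}. Apply Lemma~\ref{lem:coerc} with $\eta=\eps/C_0$, and put $A=36C_0/\eps$ and $B=C_0C_\eta$. Then $C_0|\delta|^2\leq B\cc+\eps g$. Adding \eqref{eq:moment} and $A$ times \eqref{eq:psi2} gives the claim for large $N$, with $3\eps$ in place of $\eps$.
\end{proof}

\subsection{Entropy of exchangeable laws}
After Gaussian smoothing, the gradient of a symmetric function is close to a one-particle gradient field. This is the only place where exchangeability is used.

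\begin{Lem}\label{lem:sym}
Let $0<a_0<a_1$ and $\eta>0$. There are $\Xi,C,N_0$ with the following property. Let $N\geq N_0$ and $a\in[a_0,a_1]$. Let $f\in C^1((\R^d)^N)$ be permutation symmetric with bounded gradient, and let $Z$ be a standard Gaussian vector. Then every tangent pair satisfies
\[
\bigl|\E\nabla f(v+aZ)\cdot\delta\bigr|^2\leq\E|\nabla f(v+aZ)|^2\,\Bigl(\eta\,\phi+C\int_{|\xi|\leq\Xi}|h|^2\,\dd\xi\Bigr).
\]
\end{Lem}
\begin{proof}
Normalize so that $\E|\nabla f(v+aZ)|^2=1$, and let $G(u)=\E f(u+aZ)$. Then $G$ is smooth and symmetric, and $|\nabla G(v)|\leq1$. At most $N/4$ indices have $|v_j|>2$, and fewer than $N/2$ have $\E|\nabla_jf(v+aZ)|^2>2/N$. After relabelling, we may thus assume that $|v_1|\leq2$ and that $D=\nabla_1f(v+aZ)$ satisfies $\E|D|^2\leq2/N$.

\emph{A one-particle potential.} For $u,z\in\R^d$ let $\ell(u,z)=\exp(u\cdot z/a-|u|^2/2a^2)$, and
\[
\ph_0(u)=\sqrt N\,\bigl[G(u,v_2,\dots,v_N)-G(0,v_2,\dots,v_N)\bigr].
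\]
Shifting the Gaussian gives $\nabla\ph_0(u)=\sqrt N\,\E[D\,\ell(u-v_1,Z_1)]$. So $\ph_0$ and each of its derivatives are bounded on each ball, uniformly in $N$, $f$, $v$ and $a$.

For $j\neq1$, symmetry shows that $\nabla_jG(v)$ is the value of $\nabla_1G$ at the configuration with $v_1$ and $v_j$ exchanged. Therefore
\[
\nabla_jG(v)-N^{-1/2}\nabla\ph_0(v_j)=\E[D\,Y_j],\qquad Y_j=\ell(v_j-v_1,Z_1)\bigl(\ell(v_1-v_j,Z_j)-1\bigr).
\]
For $j=1$ the left side vanishes. The variables $Y_j$ are pairwise orthogonal, since given $Z_1$ they are independent and centered. By Bessel's inequality, for every $R'$,
\begin{equation}\label{eq:bessel}
\sum_{|v_j|\leq R'}\bigl|\nabla_jG(v)-N^{-1/2}\nabla\ph_0(v_j)\bigr|^2\leq\frac{C(R')}N .
\end{equation}

\emph{Truncation.} Fix $R$, and let $M\geq1$ be a uniform bound for $|\ph_0|$ on the ball $B_R$. Choose a smooth $1$-Lipschitz function $\Theta$ with $|\Theta|\leq2M$, equal to the identity on $[-M,M]$. Choose a smooth $\chi:\R^d\to[0,1]$ with $|\nabla\chi|\leq1/(2M)$, equal to $1$ on $B_R$ and supported in some ball $B_{R'}$.

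The function $\ph=\chi\,\Theta(\ph_0)$ equals $\ph_0$ on $B_R$, and $|\nabla\ph|\leq|\nabla\ph_0|\one_{B_{R'}}+1$. Let $e_j=\nabla_jG(v)-N^{-1/2}\nabla\ph(v_j)$. By \eqref{eq:bessel}, for large $N$,
\[
\sum_{|v_j|\leq R}|e_j|^2\leq C/N,\qquad|e|\leq3+\sqrt{C/N}\leq4 .
\]
Hence $|e\cdot\delta|\leq\bigl(\sqrt{C/N}+4R^{1-p/2}\bigr)\phi^{1/2}$.

\emph{Fourier inversion.} Write $\ph(u)=\int\hat\ph(\xi)e^{\ii\xi\cdot u}\dd\xi$. The uniform bounds on $\ph$ give $|\hat\ph(\xi)|\leq C(1+|\xi|)^{-d-2}$. Thus
\[
\Bigl|N^{-1/2}\sum_j\nabla\ph(v_j)\cdot\delta_j\Bigr|=\Bigl|\int\hat\ph\,h\,\dd\xi\Bigr|\leq C\Bigl(\int_{|\xi|\leq\Xi}|h|^2\dd\xi\Bigr)^{1/2}+\frac C\Xi\,|\delta| .
\]
The constants depend on $R$, but not on $\Xi$ or $N$. Choose $R$, then $\Xi$, then $N_0$.
\end{proof}

\begin{Pro}\label{pro:entropy}
For every $\eta>0$ there are $\Xi,C,N_0$ such that, for $N\geq N_0$, every symmetric positive $C^1$ density on $\Sigma$ satisfies
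\[
H(F)\leq\eta\,I_\phi(F)+C\,I_{W_0}(F),\qquad\text{where }W_0=\int_{|\xi|\leq\Xi}|h|^2\,\dd\xi .
\]
\end{Pro}
\begin{proof}
Let $\gamma$ be the standard Gaussian measure on $(\R^d)^N$. Decompose $X_i=\av X+\Lambda V_i$ with $\Lambda>0$ and $V\in\Sigma$, and put $G(X)=F(V)$. Under $G\gamma$ the variables $\av X$, $\Lambda$ and $V$ are independent, $V$ has law $F\sigma$, and $N\Lambda^2$ is chi-square with $(N-1)d$ degrees of freedom. Moreover $\nabla\log G(X)=\delta/\Lambda$, where $\delta=\nabla\log F(V)$. Writing $H_\gamma$ and $I_\gamma$ for the functionals relative to $\gamma$, we get for $N\geq3$
\[
H_\gamma(G)=H(F),\qquad I_\gamma(G)=\E[\Lambda^{-2}]\,I(F)\leq I(F).
\]

Let $Q_\tau$ be the Ornstein--Uhlenbeck semigroup, and take $\tau=\eta/2$. Along $Q_\tau$ the derivative of $H_\gamma$ is $-I_\gamma$, and $I_\gamma$ decreases. With the Gaussian logarithmic Sobolev inequality this gives
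\begin{equation}\label{eq:ou}
H(F)\leq\tau I(F)+\tfrac12I_\gamma(Q_\tau G).
\end{equation}

The function $G$ is bounded above and below, so $f=\log Q_\tau G$ is smooth and symmetric with bounded gradient. Using $\nabla Q_\tau=e^{-\tau}Q_\tau\nabla$ and self-adjointness, we have for $X\sim G\gamma$
\[
I_\gamma(Q_\tau G)=e^{-\tau}\,\E\bigl[\Lambda^{-1}Q_\tau\nabla f(X)\cdot\delta\bigr],\qquad\E\bigl[Q_\tau|\nabla f|^2(X)\bigr]=I_\gamma(Q_\tau G).
\]
On the event $1\leq\Lambda\leq d$, apply Lemma~\ref{lem:sym} to $u\mapsto f\bigl(e^{-\tau}(\av X+\Lambda u)\bigr)$, with $a=\sqrt{e^{2\tau}-1}/\Lambda$. This gives
\[
|Q_\tau\nabla f(X)\cdot\delta|^2\leq Q_\tau|\nabla f|^2(X)\,\bigl(\tfrac\eta2\phi+CW_0\bigr)(V,\delta).
\]
Off this event, the same bound holds with $|\delta|^2$ as the last factor. By Cauchy--Schwarz and independence,
\[
I_\gamma(Q_\tau G)\leq\tfrac\eta2I_\phi(F)+CI_{W_0}(F)+\E\bigl[\Lambda^{-2}\one_{\Lambda\notin[1,d]}\bigr]\,I(F).
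\]
The last expectation is $o(1)$, because $\Lambda\to\sqrt d$ in probability and $\E\Lambda^{-4}$ is bounded for large $N$. Inserting this in \eqref{eq:ou} concludes the proof.
\end{proof}

\subsection{Proof of the theorems and corollaries}
We first prove \eqref{eq:I} in each theorem, and then deduce \eqref{eq:W} and \eqref{eq:H}.

\begin{proof}[Proof of \eqref{eq:I} in Theorem~\ref{thm:1}]
By Lemma~\ref{lem:coupling}(iii), it suffices to find a form $G$ with $|\delta|^2\leq G\leq C\phi$ and $\calA G\leq-rG$.

Apply Proposition~\ref{pro:lyap} with $\eps=\frac12\min(1/2,(p-2)/4)\leq\rho_p/2$. For $N\geq N_0$, take $G=g+4B|\delta|^2$. By Lemma~\ref{lem:coupling}(ii),
\[
\calA G\leq-\eps g\leq-\frac\eps{1+4B}\,G .
\]

Now let $3\leq N<N_0$, and put $\chi=1-\Tr\Gamma^2\leq2(1-\|\Gamma\|)$. Lemma~\ref{lem:special} and the bound $|v_i-v_j|^2\leq2N$ give $\cc_0\geq\chi|\delta|^2/(4N)$. On $\Sigma$ we have $|v_i|^2\leq N-1$, so \eqref{eq:psi} gives
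\[
\calL\psi\leq-1+\tfrac d{d-1}\chi+\tfrac{N+2}{2N}\leq-\tfrac16+\tfrac32\chi .
\]
By \eqref{eq:prod}, the form $G=(1+\frac\psi{24N})|\delta|^2$ satisfies $\calA G\leq-\frac1{144N}|\delta|^2$. This suffices, because $N_0$ depends only on $d$ and $p$.

For $N=2$ we have $\cc_0=|\delta|^2$, and we take $G=|\delta|^2$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:I} in Theorem~\ref{thm:2}]
We may assume that $\eps$ is small. Take $g$ and $B$ from Proposition~\ref{pro:lyap}, and put $\bar b=8B/\eps$. If the mass of $b$ exceeds $\bar b$, there is $L$ with $\eps\kappa_L>B$. All constants below depend on $b$ only through $L$, and the same $L$ works for the truncations $b_n$ with $n$ large.

Let $C_1=C_dL$. Lemma~\ref{lem:coupling}(iii) and Propositions~\ref{pro:lyap} and~\ref{pro:smooth} give, along the flow,
\begin{equation}\label{eq:step1}
\frac{\dd}{\dd t}\bigl(I_g+\eps I+\eps C_1H\bigr)\leq-(\rho_p-\eps)\,I_g .
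\end{equation}
The density $F_t$ stays symmetric. Apply Proposition~\ref{pro:entropy} with $\eta=1/C_1$. This fixes $\Xi$, and we let $W$ be the corresponding form of Proposition~\ref{pro:low}. There is then a constant $\beta$ such that, for large $N$,
\[
C_1H\leq I_g+\beta I_W .
\]
Define
\[
\calE=I_g+\eps I+\eps C_1H+\beta I_W .
\]
Since $I\leq I_\phi\leq I_g$, we have
\[
I\leq\calE\leq(1+2\eps)(I_g+\beta I_W)\leq CI_\phi .
\]
Take $N_0$ so large that the $o(1)$ in Proposition~\ref{pro:low} is at most $\eps/\beta$. Adding $\beta$ times that estimate to \eqref{eq:step1}, we obtain
\[
\frac{\dd\calE}{\dd t}\leq-(\rho_p-2\eps)(I_g+\beta I_W)\leq-\frac{\rho_p-2\eps}{1+2\eps}\,\calE\leq-(\rho_p-4\eps)\,\calE .
\]
This is \eqref{eq:I}, after renaming $\eps$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:W} and \eqref{eq:H}]
For $\tau>0$, the law $\pi_0R_\tau$ has a smooth positive density, and it is exchangeable if $\pi_0$ is. It evolves into $\pi_tR_\tau$, since the two semigroups commute. By \eqref{eq:I}, Lemma~\ref{lem:heat} and the first bound in \eqref{eq:heat},
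\[
I(\pi_tR_\tau)\leq CNM_p(\pi_0)\,e^{-rt}\times\begin{cases}1/\tau&\text{if }\tau\leq1,\\ e^{1-\tau}&\text{if }\tau\geq1.\end{cases}
\]
The square root is integrable in $\tau$, and \eqref{eq:heat} gives \eqref{eq:W}.

Both semigroups decrease $I$, so we also have $I(\pi_tR_\tau)\leq I(\pi_0)$. Using this for $\tau\leq e^{-rt}$ and the previous bound for larger $\tau$,
\[
H(\pi_t)\leq e^{-rt}I(\pi_0)+C(1+rt)\,e^{-rt}NM_p(\pi_0).
\]
An arbitrarily small decrease of $r$ absorbs the factor $1+rt$. This completes the proofs of Theorems~\ref{thm:1} and~\ref{thm:2}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:exp} and~\ref{cor:kin}]
Corollary~\ref{cor:exp} combines Theorem~\ref{thm:2} with Lemmas~\ref{lem:cex1} and~\ref{lem:cex2}.

For Corollary~\ref{cor:kin}, assume first that $b$ is finite. Choose points $v^N\in\Sigma$ whose empirical measures converge to $f_0$ together with their $p$-th moments. A centered and rescaled independent sample will do. Start the system from a uniform permutation of $v^N$. By propagation of chaos for bounded collision rates \cite{Kac,Szn}, the law of one particle at time $t$ converges weakly to $f_t$. The one-particle marginal of $\sigma$ converges to $\mathcal N(0,\Id/d)$. The $W_2$ distance between these marginals is at most $\calW(\pi_t,\sigma)$, so \eqref{eq:W} and lower semicontinuity give the claim. The constants are uniform along the truncations $b_n$, which covers infinite $b$.
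\end{proof}

\end{document}
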